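\documentclass{amsart}

\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\Co{{\mathcal C}}
\newcommand\F{{\mathcal F}}
\newcommand\G{{\mathcal G}}
\newcommand\Lp{{\mathcal L}}
\newcommand\Pa{{\mathcal P}}
\newcommand\W{{\mathcal W}}
\newcommand\E{{\mathbb E}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\dd{\,{\rm d}}
\newcommand\one{{\mathbf 1}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Reeb flows]{Reeb flows in dimension three: exponential mixing of
equilibrium states}
\author{Claude}
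\date{Autonomous unpublished manuscript}

\begin{abstract}
We study equilibrium states of smooth three-dimensional Reeb flows by
lifting the potential to the bundle of Legendrian lines and summing weights
over the pieces of iterated leaves. Under a pressure gap, and without uniform
hyperbolicity, we prove that they mix exponentially fast. This covers every
ergodic measure of maximal entropy as soon as the entropy is positive, and in
particular Knieper's measure on surfaces of nonpositive curvature.
\end{abstract}
\maketitle

\section{Introduction}

The geodesic flow of a closed surface of negative curvature has a unique
measure of maximal entropy. Dolgopyat \cite{Do} proved that this measure, like
the equilibrium state of any H\"older potential, has exponential decay of
correlations. His method has since been carried to contact Anosov flows
\cite{Li,GLP,St} and to all mixing smooth Anosov flows in dimension three
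\cite{TZ}.

Much of the qualitative picture survives the loss of uniform hyperbolicity. On
a rank one manifold of nonpositive curvature, the measure of maximal entropy is
still unique \cite{Kn}, and so are many other equilibrium states \cite{BCFT}. A
smooth nonsingular flow in dimension three with positive entropy has finitely
many ergodic measures of maximal entropy \cite{Za}. For a Reeb flow these
measures are Bernoulli \cite{LLS}. The quantitative picture is less complete,
and one is led to the following questions.
\begin{itemize}
\item Does Knieper's measure on a surface of nonpositive curvature mix
exponentially fast?
\item What happens for an arbitrary metric on a surface, or an arbitrary Reeb
flow, with positive entropy?
\item What happens for other equilibrium states, such as those of the multiples
of the unstable Jacobian?
\end{itemize}
For surface \emph{diffeomorphisms}, exponential mixing was established recently
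by Buzzi, Crovisier and Sarig \cite{BCS2}. For flows, Burguet, Luo and Yang
\cite{BLY} proved the analogue of their recurrence property. This does not give
a rate of mixing, since it says nothing about the flow direction. We are not
aware of any earlier rate of mixing in the above generality, even for the first
question.

\medskip

In this paper we prove exponential mixing in all three cases, the last one
under a pressure gap. There are two obstacles. First, the flow may have
elliptic islands, flat cylinders or homoclinic tangencies. There is then no
cone field, and the unstable Jacobian is in general only measurable. Second,
Dolgopyat's argument uses a differentiable stable foliation and a doubling
measure, and we have neither.

For the first obstacle we use the point of view of Gou\"ezel and Liverani
\cite{GL}. They observed that a potential such as the unstable Jacobian comes
from a regular function on a Grassmannian bundle. They also showed that its
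pressure is governed by weighted sums over the pieces of iterated
\emph{admissible leaves}, estimated uniformly in the leaf. Their leaves are
tangent to a cone field, but these two ideas do not require one. We take as
leaves all Legendrian curves with bounded derivatives, and we let the weight
depend also on how much the tangent line has been contracted in the past. For
the second obstacle, the contact form turns the oscillating phase into an area,
and we replace the doubling property by a stopping time argument.

The proof goes through the following steps.
\begin{enumerate}
\item A weighted sum over leaves shows that no entropy is produced while the
tangent line is strongly contracted (Lemma \ref{lem:main}).
\item Hence almost maximizing measures give a definite mass to a fixed Pesin
block (Proposition \ref{prop:limit} and Corollary \ref{cor:tight}).
\item In the coding of Buzzi, Crovisier and Lima \cite{BCL}, return times then
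have exponential tails (Proposition \ref{prop:tail}). The temporal distance is
comparable to the inverse of the unstable Jacobian (Lemma \ref{lem:area}).
\item These properties give an $L^2$ contraction for the twisted transfer
operators, uniformly in the frequency (Proposition \ref{prop:L2}).
\item The correlations are recovered from their Laplace transform in Section
\ref{sec:corr}.
\end{enumerate}
The main external inputs are Yomdin's reparametrizations, the
Ledrappier--Young description of entropy, and the coding of \cite{BCL} with its
thermodynamic formalism. They are stated where they are used. Section
\ref{sec:rel} compares our arguments with earlier ones, and Section
\ref{sec:ex} contains examples.

\medskip

Let us now state the result. Let $M$ be a closed three-dimensional manifold,
$\alpha$ a $\Co^\infty$ contact form, $\xi=\ker\alpha$, and $g^t$ the Reeb flow.
We embed $M$ in a Euclidean space and use the induced Riemannian metric. Let
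$\pr:\G\to M$ be the bundle of lines contained in $\xi$, and $\hat g^t$ the flow
induced on $\G$. Set
\[
J_t(x,E)=\log\norm{Dg^t(x)|_E},\qquad J=\partial_tJ_t|_{t=0}.
\]
The function $J$ is smooth on $\G$.

The flow preserves the area form $d\alpha$ on $\xi$. Hence the Lyapunov
exponents on $\xi$ of an ergodic probability measure $\nu$ are of the form
$\pm\lambda(\nu)$, with $\lambda(\nu)\geq0$. We say that $\nu$ is
\emph{hyperbolic} if $\lambda(\nu)>0$. Its unstable and stable lines then define
two lifts $\nu^u$ and $\nu^s$ to $\G$. For a H\"older function $\phi:\G\to\R$,
let
\begin{align*}
P(\phi)&=\sup\Big\{h(\nu)+\int\phi\dd\nu^u\;:\;\nu\text{ ergodic and
hyperbolic}\Big\},\\
P_0(\phi)&=\max\Big\{\int\phi\dd\omega\;:\;\omega\text{ a $\hat g$-invariant
probability},\ \int J\dd\omega\geq0\Big\}.
\end{align*}
Here $h(\nu)$ is the entropy of $g^1$. An \emph{equilibrium state} is an ergodic
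hyperbolic measure realizing $P(\phi)$.

\begin{thm}\label{thm:main}
Assume that $P(\phi)>P_0(\phi)$. Then the set of equilibrium states of $\phi$ is
finite and nonempty. For each equilibrium state $\mu$ and each
$\vartheta\in(0,1]$, there are $C,c>0$ such that, for all
$\psi_1,\psi_2\in\Co^\vartheta(M)$ and all $t\geq0$,
\[
\left|\int\psi_1\cdot\psi_2\circ g^t\dd\mu-\int\psi_1\dd\mu\int\psi_2\dd\mu
\right|\leq Ce^{-ct}|\psi_1|_{\Co^\vartheta}|\psi_2|_{\Co^\vartheta}.
\]
\end{thm}

The new part of this statement is the decay of correlations. Measures of
positive entropy are hyperbolic, so for $\phi=0$ the assumption is just that the
topological entropy is positive.

\begin{cor}\label{cor:mme}
Every ergodic measure of maximal entropy of a $\Co^\infty$ Reeb flow with
positive topological entropy on a closed three-manifold is exponentially mixing
for H\"older observables.
\end{cor}

More generally, for a H\"older potential on $M$, the assumption means that no
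equilibrium state in the usual sense has zero entropy (see Section
\ref{sec:ex}).

\section{Admissible leaves}\label{sec:leaves}

We write $P=P(\phi)$ and $P_0=P_0(\phi)$. We fix $R>0$ with
$\norm{Dg^t}\leq e^{R|t|}$ for all $t$, so that $|J|\leq R$. The letters $C,c$
denote positive constants which may change from line to line. The notation
$a\asymp b$ means $C^{-1}b\leq a\leq Cb$.

\subsection{Measures on the Grassmannian}

Let $\omega$ be an ergodic measure on $\G$ and let $\nu=\pr_*\omega$. By the
theorems of Birkhoff and Oseledets, $\int J\dd\omega=\pm\lambda(\nu)$. If this
number is positive then $\omega=\nu^u$, and if it is negative then
$\omega=\nu^s$. If it vanishes then $h(\nu)=0$, by Ruelle's inequality
$h(\nu)\leq\lambda(\nu)$. In particular, every equilibrium state $\mu$ satisfies
\begin{equation}\label{eq:exponent}
\lambda(\mu)\geq h(\mu)\geq P-P_0=:4\chi>0.
\end{equation}

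The \emph{depth} of $\zeta\in\G$ is $s(\zeta)=\sup_{t\leq0}J_t(\zeta)
\in[0,\infty]$. It is not continuous, so we add it as a coordinate. Let
$\bar J_t=\max_{0\leq t'\leq t}J_{t'}$. The formula
\[
\tilde g^t(\zeta,s)=\big(\hat g^t\zeta,\ \max(s,\bar J_t(\zeta))-J_t(\zeta)\big)
\]
defines a continuous semiflow on the compact space $\tilde\G=\G\times[0,\infty]$.
It preserves the graph of the depth. If $\nu$ is hyperbolic, the depth is finite
$\nu^u$-almost everywhere, and we denote by $\tilde\nu$ the lift of $\nu^u$ to
this graph.

On $\{s<\infty\}$ we have $s\circ\tilde g^1-s=(\bar J_1-s)^+-J_1$. A bounded
coboundary has zero mean. Hence every invariant measure $\tilde\omega$ carried by
$\{s<\infty\}$ satisfies
\begin{equation}\label{eq:balance}
\int J\dd\tilde\omega=\int(\bar J_1-s)^+\dd\tilde\omega\geq0.
\end{equation}

\subsection{Leaves and their pieces}

\begin{defin}
Let $r\geq2$ be an integer. An \emph{admissible leaf} is a $\Co^r$ map
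$\gamma:[0,1]\to M$, tangent to $\xi$, whose derivatives of orders $1,\dots,r$
are bounded by $1$. We denote their set by $\W_r$. A \emph{piece of $\gamma$ at
time $L$} is a $\Co^r$ map $\theta:[0,1]\to[0,1]$ such that $|\theta'|\leq1$ and
$g^L\circ\gamma\circ\theta\in\W_r$.
\end{defin}

We use Yomdin's theorem \cite{Yo,Gr} in the following form (see also
\cite{Bu}).

\begin{lem}\label{lem:yomdin}
There are $\ve_r,C_r>0$ with the following property. Let $\gamma\in\W_r$ and
$L\in\N$, and let $A\subset M$ satisfy $\diam g^n(A)\leq\ve_r$ for
$0\leq n\leq L$. Then $\gamma^{-1}(A)$ is covered by the images of at most
$C_re^{2RL/r}$ pieces at time $L$.
\end{lem}

\begin{lem}\label{lem:short}
If $L$ is large enough then, for every $\gamma\in\W_r$, the set
$\{|\gamma'|\leq e^{-2RL}\}$ is covered by the images of at most
$4rC_re^{6RL/r}$ pieces at time $L$.
\end{lem}

\begin{proof}
Let $\delta=e^{-2RL}$. Cut $[0,1]$ into at most $2e^{4RL/r}$ intervals of length
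at most $\delta^{1/(r-1)}$. On each of them, $\gamma'$ is within $\delta$ of a
polynomial $\Pi$ of degree at most $r-2$. The set $\{|\Pi|\leq2\delta\}$ contains
the points to be covered, and it has at most $2r$ components. On each component
$|\gamma'|\leq3\delta$. So the image of the component under $g^n\circ\gamma$ has
diameter at most $3e^{-RL}\leq\ve_r$ for $0\leq n\leq L$. We conclude by Lemma
\ref{lem:yomdin}.
\end{proof}

\subsection{The weighted sum}

Let $\Pa$ be a finite Borel partition of $M$ of diameter at most $\ve_r$, and let
$\Pa_L=\bigvee_{n=0}^Lg^{-n}\Pa$. Let $K\geq3RL$, and let $(w_A)_{A\in\Pa_L}$ be
positive numbers with sum at most $2$. Define a weight on $\tilde\G$ by
\[
w(\zeta,s)=\begin{cases}w_A&\text{if $s\leq K$ and $\pr\zeta\in A$,}\\
1&\text{if $s>K$.}\end{cases}
\]

\begin{lem}\label{lem:main}
There is $C'_r$ such that, for $L$ large enough, every hyperbolic measure $\nu$
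which is ergodic for $g^L$ satisfies
\[
L\,h(\nu)\leq-\int\log w\dd\tilde\nu+\frac{6RL}r+C'_r.
\]
\end{lem}

\begin{proof}
To a leaf $\gamma$ we attach a family of weighted pieces. For each $A\in\Pa_L$,
we take the pieces given by Lemma \ref{lem:yomdin}, with weight $w_A$. We add
the pieces given by Lemma \ref{lem:short}, with weight $1$. Whatever the leaf,
the sum of the weights is at most $\varrho=(4r+2)C_re^{6RL/r}$.

Each piece produces a new leaf, so the construction can be iterated. A
\emph{branch} of length $n$ is a sequence of successive pieces
$(\theta_1,\dots,\theta_n)$. Its leaves are
$\gamma_j=g^{jL}\circ\gamma\circ\theta_1\circ\dots\circ\theta_j$, and its weight
is the product of the weights of the $\theta_j$. The branches of length $n$ have
total weight at most $\varrho^n$.

The strong unstable manifolds of $\nu$ are $\Co^\infty$ curves tangent to $\xi$.
Fix a typical one, with its conditional measure for a subordinate partition. By
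Birkhoff's theorem, we can find a subset $Y$ of positive conditional measure and
numbers $K_0,n_0$ as follows. For $y\in Y$, the line $\zeta=(y,E^u(y))$ satisfies
$s(\zeta)\leq K_0$ and
\begin{equation}\label{eq:birkhoff}
\prod_{j=0}^{n-1}w\big(\tilde g^{jL}(\zeta,s(\zeta))\big)\geq
\exp\Big(n\int\log w\dd\tilde\nu-n\Big)\qquad(n\geq n_0).
\end{equation}
Shrinking $Y$, we may assume that it lies in the image of a leaf $\gamma$ which
parametrizes a part of the unstable manifold, with $|\gamma'|\leq e^{-K_0}$.

Let $y\in Y$. Suppose that we have found a branch of length $j$ and a parameter
$t_j$ with $\gamma_j(t_j)=g^{jL}y$. Pieces have derivative at most $1$, and so do
leaves. Therefore
\[
\log|\gamma_j'(t_j)|\leq J_{jL}(\zeta)-\max\Big(K_0,\max_{i\leq j}
J_{iL}(\zeta)\Big)\leq RL-s(\hat g^{jL}\zeta).
\]
If $s(\hat g^{jL}\zeta)>K$, then $|\gamma_j'(t_j)|\leq e^{-2RL}$, and we continue
the branch with a piece of weight $1$ covering $t_j$. Otherwise we continue with
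a piece attached to the atom of $\Pa_L$ containing $g^{jL}y$. In this way $y$ is
covered by a branch of length $n$ whose weight is the left side of
\eqref{eq:birkhoff}. So $Y$ is covered by at most
\[
\exp\Big(n\log\varrho+n-n\int\log w\dd\tilde\nu\Big)
\]
branches. For every $\ve>0$, each branch can be cut into $\lceil1/\ve\rceil$ arcs
whose first $n$ images under $g^L$ have length at most $\ve$.

By Ledrappier and Young \cite[\S7]{LY}, the conditional measure of the unstable
Bowen ball of order $n$ and radius $\ve$ around a typical point decays at the
exponential rate $h(g^L,\nu)=L\,h(\nu)$, when $n\to\infty$ and then $\ve\to0$.
Since $Y$ has positive conditional measure, we obtain
$L\,h(\nu)\leq\log\varrho+1-\int\log w\dd\tilde\nu$.
\end{proof}

\section{Almost maximizing measures}\label{sec:var}

A sequence $(\nu_k)$ of ergodic hyperbolic measures is \emph{maximizing} if
$h(\nu_k)+\int\phi\dd\nu_k^u\to P$.

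\subsection{Limits in the Grassmannian}

\begin{prop}\label{prop:limit}
Every maximizing sequence has a subsequence along which
$\nu_k^u\to\int\mu^u\dd\Pi(\mu)$ and $\nu_k^s\to\int\mu^s\dd\Pi(\mu)$, where
$\Pi$ is a probability measure on the set of equilibrium states. In particular,
equilibrium states exist.
\end{prop}

\begin{proof}
Extract a subsequence with $\tilde\nu_k\to\tilde\omega$. Let $\omega_1$ and
$\omega_\infty$ be the projections to $\G$ of the restrictions of $\tilde\omega$
to the invariant sets $\{s<\infty\}$ and $\{s=\infty\}$. Let $p$ be the mass of
$\omega_1$, and let $m_1=\pr_*\omega_1$.

The function $(\bar J_1-s)^+$ is continuous on $\tilde\G$ and vanishes when
$s=\infty$. Apply \eqref{eq:balance} to $\tilde\nu_k$, pass to the limit, and
subtract the same identity for the restriction of $\tilde\omega$ to
$\{s<\infty\}$. We get $\int J\dd\omega_\infty=0$, whence
\begin{equation}\label{eq:infty}
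\int\phi\dd\omega_\infty\leq(1-p)P_0.
\end{equation}

We claim that
\begin{equation}\label{eq:entropy}
\limsup_k h(\nu_k)\leq p\,h(m_1/p),
\end{equation}
where the right side is $0$ if $p=0$. An ergodic flow is ergodic at all but
countably many times. After changing the unit of time, we may thus assume that
every $\nu_k$ is ergodic for every $g^L$, $L\geq1$.

Fix $r$. Choose $\Pa$ whose boundary is negligible for the projection of
$\tilde\omega$ to $M$, and choose $K\geq3RL$ with $\tilde\omega\{s=K\}=0$. Take
$w_A=m_1(A)+1/\#\Pa_L$. Then $\log w$ is bounded and $\tilde\omega$-almost
everywhere continuous. Moreover, the set $\{\pr\zeta\in A,\ s\leq K\}$ has
$\tilde\omega$-measure at most $m_1(A)$. Lemma \ref{lem:main} gives
\[
L\limsup_kh(\nu_k)\leq-\sum_{A\in\Pa_L}m_1(A)\log m_1(A)+\frac{6RL}r+C_r'.
\]
Dividing by $L$, and letting $L$ and then $r$ tend to infinity, we obtain
\eqref{eq:entropy}.

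By \eqref{eq:balance}, almost every ergodic component $\omega$ of $\omega_1$
satisfies $\int J\dd\omega\geq0$. Either it is the unstable lift of a hyperbolic
measure, and then $h(\pr_*\omega)+\int\phi\dd\omega\leq P$. Or its projection has
zero entropy, and then the same quantity is at most $P_0<P$. With
\eqref{eq:infty} and \eqref{eq:entropy}, this yields $P\leq pP+(1-p)P_0$. Hence
$p=1$, and almost every component of $\omega_1$ is the unstable lift of an
equilibrium state. This defines $\Pi$.

Finally, let $\omega'$ be a limit of $\nu_k^s$. It projects to $m_1$, and
\[
\int J\dd\omega'=-\lim_k\int J\dd\nu_k^u=-\int\lambda(\mu)\dd\Pi(\mu).
\]
Its ergodic components are of the form $\mu^u$ or $\mu^s$, and this identity
leaves no room for the first kind.
\end{proof}

\subsection{Pesin blocks}

Let $0<\ve\leq\chi$ and $K\geq1$. Denote by $\Lambda_K(\ve)$ the set of points $q$
along whose orbit there is an invariant splitting $\xi=E^s\oplus E^u$ into lines
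such that
\[
\max\Big(\norm{Dg^{t'}|_{E^s(g^tq)}},\ \norm{Dg^{-t'}|_{E^u(g^tq)}}\Big)
\leq Ke^{\ve|t|-2\chi t'}\qquad(t\in\R,\ t'\geq0).
\]

\begin{cor}\label{cor:tight}
For every $\ve\in(0,\chi]$ and every maximizing sequence, there is $K$ such that
$\nu_k(\Lambda_K(\ve))\geq1/2$ for infinitely many $k$.
\end{cor}

\begin{proof}
Pass to the subsequence of Proposition \ref{prop:limit}, and take $\delta>0$ with
$16\delta(R+3\chi)\leq\ve$. By \eqref{eq:exponent}, if $L$ is large, the open sets
$\{J_{-L}<-3\chi L\}$ and $\{J_L<-3\chi L\}$ have measure greater than $1-\delta$
for $\lim\nu_k^u$ and $\lim\nu_k^s$ respectively. The same is then true for
$\nu_k^u$ and $\nu_k^s$ when $k$ is large.

Call $q$ \emph{bad} if $E^u(q)$ is outside the first set or $E^s(q)$ is outside
the second. Bad points have $\nu_k$-measure at most $2\delta$. Apply the maximal
ergodic theorem to $g^L$ and to $g^{-L}$. We get a set of measure at least $1/2$
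of points $q$ such that, for every $n$, at most $16\delta(n+1)$ of the points
$g^{jL}q$, $|j|\leq n$, are bad. For such a point, and for $i\in\Z$, $n\geq0$,
\[
\log\norm{Dg^{nL}|_{E^s(g^{iL}q)}}\leq-3\chi Ln+\ve L(|i|+n+1).
\]
The same bound holds for $Dg^{-nL}$ on $E^u$. So $q\in\Lambda_K(\ve)$, with $K$
independent of $k$.
\end{proof}

\section{The symbolic model}\label{sec:model}

\subsection{The coding}

For a two-sided Markov shift $(\Sigma,\sigma)$, let $\Sigma^\#$ be the set of
sequences in which some symbol occurs infinitely often in the future, and some
symbol occurs infinitely often in the past. The next statement gathers what we
need from \cite{BCL}, applied with the number $\chi$ of \eqref{eq:exponent}.

\begin{thm}[Buzzi--Crovisier--Lima]\label{thm:coding}
There are a Markov shift $\Sigma$ on a countable locally finite graph, a function
$\rho:\Sigma\to\R_+$ bounded away from $0$ and $\infty$, and a map
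$\pi:\Sigma\to M$ with $\pi(\sigma z)=g^{\rho(z)}\pi(z)$, having the following
properties.
\begin{enumerate}
\item There is an equivariant family of lines $E^u(z)\subset\xi_{\pi(z)}$,
exponentially contracted in the past. The maps $\rho$, $\pi$ and $E^u$ are
H\"older: for some $\kappa<1$, they vary by $O(\kappa^n)$ among sequences which
agree on $[-n,n]$. Moreover, $d(\pi\sigma z,\pi\sigma z')\asymp d(\pi z,\pi z')$
if $z_0=z_0'$ and $z_1=z_1'$.

\item The map $(z,t)\mapsto g^t\pi(z)$ is finite-to-one on
$\{z\in\Sigma^\#,\ 0\leq t<\rho(z)\}$. Every ergodic measure $\nu$ with
$\lambda(\nu)>\chi$ is the image under this map of the suspension of an ergodic
measure on $\Sigma$.

\item There is a directed graph of \emph{charts}. A chart is a smooth, uniformly
Lipschitz embedding $\Psi$ of a square $\hat Q(\Psi)\subset[-1,1]^2$ into $M$,
transverse to the flow, together with a smaller concentric square $Q(\Psi)$.
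Each symbol is \emph{covered} by finitely many charts, and by at least one. Each
chart covers finitely many symbols. If $\Psi$ covers $z_0$, then
$\pi(z)\in\Psi(Q(\Psi))$.

\item A \emph{chain} is a path $(\Psi_k)_{k\in\Z}$ in this graph. Each edge
$\Psi_k\to\Psi_{k+1}$ carries a smooth holonomy $q\mapsto g^{T_k(q)}q$, which
reads in the charts as a map $F_k:\hat Q(\Psi_k)\to\R^2$. The derivatives $DF_k$
are uniformly H\"older. They are close to matrices ${\rm diag}(A_k,B_k)$ with
$C^{-1}\leq|A_k|\leq e^{-c}$ and $e^c\leq|B_k|\leq C$, the error being as small
as we wish in terms of $c$ and $C$.

The points of $Q(\Psi_0)$ whose forward orbit stays in the squares
$\hat Q(\Psi_k)$ form the \emph{stable graph} of the chain. It is a $\Co^1$ graph
of slope at most $1/2$ over the whole horizontal side of $Q(\Psi_0)$. Backward
orbits define in the same way the \emph{unstable graph}, over the vertical side.

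\item There is $N_0$ such that, if $\Psi$ covers $z_0$, there is a chain with
$\Psi_0=\Psi$ which is \emph{adapted} to $z$. This means that there are integers
$n_k$, with $n_0=0$ and $1\leq n_{k+1}-n_k\leq N_0$, such that $\Psi_k$ covers
$z_{n_k}$ and
\[
T_k(\pi\sigma^{n_k}z')=\sum_{n_k\leq j<n_{k+1}}\rho(\sigma^jz')
\]
for every $z'$ which agrees with $z$ on $[n_k,n_{k+1}]$. The unstable graph of
this chain is tangent at $\pi(z)$ to $E^u(z)$, modulo the flow direction.

\item For each $\delta>0$, only finitely many charts have
$\diam Q(\Psi)>\delta$. There are $\ve_0,C>0$ such that, if $z\in\Sigma^\#$ and
$\Psi$ covers $z_0$, then
\[
\diam Q(\Psi)\geq C^{-1}\inf_{t\in\R}e^{\ve_0|t|}\,
\mathcal N(g^t\pi z)^{-C}.
\]
Here $\mathcal N$ is defined in terms of the stable and unstable lines by
\[
\mathcal N^2=\frac1{\sin^2\angle(E^s,E^u)}\int_0^\infty e^{2\chi t}
\Big(\norm{Dg^t|_{E^s}}^2+\norm{Dg^{-t}|_{E^u}}^2\Big)\dd t.
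\]
\end{enumerate}
\end{thm}

Let us indicate where these items come from. The shift $\Sigma$ is the second,
finite-to-one coding of \cite{BCL}, and (1), (2) belong to the detailed form of
their main theorem. The last assertion of (1) holds because
$\pi z\mapsto\pi\sigma z$ is a holonomy between two discs from a finite family.
Our charts are their double charts, and our chains are their generalized
pseudo-orbits. Symbols are subsets of the section, and $\Psi$ covers a symbol
when the latter is contained in the element $Z(\Psi)$ of the Markov cover. Item
(3) is the local finiteness of this cover and of its refinement. Item (4) is the
form of the holonomies in Pesin charts, together with the stable manifold
theorem. Item (5) is the comparison between the two codings. Item (6) combines
the discreteness in the coarse graining theorem with the inverse
theorem.\footnote{The paper \cite{BCL} uses the linear Poincar\'e flow on the
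normal bundle. Projection along the flow conjugates it to $Dg^t|_\xi$, with
bounded norms, and this only changes constants.}

\begin{lem}\label{lem:finite}
There is $\ve\in(0,\chi]$ such that, for every $K$, the set
$\{z_0:z\in\Sigma^\#,\ \pi(z)\in\Lambda_K(\ve)\}$ is finite.
\end{lem}

\begin{proof}
Let $q\in\Lambda_K(\ve)$ and $K'=Ke^{\ve|t|}$. At the point $g^tq$, the integral
in $\mathcal N^2$ is $O(K'^2)$. After the time $t'=\chi^{-1}\log(2K')$, unit
vectors of $E^s$ and $E^u$ at this point have norms at most $1/4$ and at least
$2$ respectively. Their angle is therefore at least $ce^{-Rt'}$. Hence
$\mathcal N(g^tq)\leq C(Ke^{\ve|t|})^{1+R/\chi}$. If $\ve$ is small, (6) bounds
$\diam Q(\Psi)$ from below in terms of $K$. We conclude by (6) and (3).
\end{proof}

\subsection{Return times}

Define a H\"older function on $\Sigma$ by
\[
\bar\phi(z)=\int_0^{\rho(z)}(\phi-P)\big(\hat g^t(\pi z,E^u(z))\big)\dd t.
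\]
An ergodic measure $m$ on $\Sigma$ is carried by $\Sigma^\#$, and it projects to
a hyperbolic measure $\nu_m$ on $M$. Finite-to-one maps preserve entropy, so
Abramov's formula gives
\begin{equation}\label{eq:abramov}
h(m)+\int\bar\phi\dd m=\Big(h(\nu_m)+\int\phi\dd\nu_m^u-P\Big)\int\rho\dd m
\leq0.
\end{equation}
By \eqref{eq:exponent} and (2), every equilibrium state is of the form $\nu_m$,
with equality in \eqref{eq:abramov}.

We recall the description of such measures (\cite{BS}, and \cite{Sa} for the
two-sided case). Each irreducible component of $\Sigma$ carries at most one
measure $m$ with equality in \eqref{eq:abramov}, and $m$ has full support in this
component. Let $p_W(x)$ be the conditional probability that the past ends with
the word $W$, given the future $x=(z_j)_{j\geq0}$. Increasing $\kappa$ if
necessary, we have, uniformly in $W$,
\begin{equation}\label{eq:gibbs}
|\log p_W(x)-\log p_W(x')|\leq C\kappa^n\quad\text{if $x,x'$ share their first
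$n\geq1$ symbols.}
\end{equation}
Moreover, $m[z_0\dots z_n]\leq C(z_0,z_n)\exp\sum_{j<n}\bar\phi(\sigma^jz)$. It
follows from \eqref{eq:gibbs} that, for a symbol $e$ and words $W,W'$ with $WeW'$
admissible,
\begin{equation}\label{eq:markov}
m[WeW']\,m[e]\asymp m[We]\,m[eW'].
\end{equation}

\begin{prop}\label{prop:tail}
There are finitely many equilibrium states. Let $\nu_m$ be one of them, and let
$o$ be a symbol with $m[o]>0$. Then the first return time to $[o]$ has an
exponential moment for $m$.
\end{prop}

\begin{proof}
Corollary \ref{cor:tight} and Lemma \ref{lem:finite} have the following
consequence, since $\rho$ is bounded away from $0$ and $\infty$.
\begin{itemize}
\item[$(*)$] If $m_k$ are ergodic measures on $\Sigma$ with
$h(m_k)+\int\bar\phi\dd m_k\to0$, there is a finite set $F$ of symbols such that
$\limsup m_k\{z_0\in F\}>0$.
\end{itemize}
If there were infinitely many equilibrium states, by $(*)$ two of their lifts
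would charge the same symbol. They would lie in the same irreducible component,
which is impossible.

Let us now work in the component of $m$. For a finite set $F\ni o$ of symbols,
call \emph{excursion} a word $z_0\dots z_n$ whose two end symbols, and no others,
belong to $F$. Its weight is $\exp\sum_{j<n}\bar\phi(\sigma^jz)$, for some $z$ in
the corresponding cylinder. Let $Z_n(F)$ be the total weight of the excursions of
length $n$. We claim that $Z_n(F)$ decays exponentially for some $F$.

Suppose not, and let $F_k$ be finite sets increasing to the whole alphabet. For
each $k$, there are two symbols $e,e'\in F_k$ and arbitrarily large $n$ such that
the excursions of length $n$ from $e$ to $e'$ have total weight at least
$e^{-n/k}$. Close them by a fixed path from $e'$ to $e$. Concatenate the
resulting loops independently, with probabilities proportional to their weights,
and average over the shifts. This gives an ergodic measure $m_k$. If $n$ is large
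enough, then $h(m_k)+\int\bar\phi\dd m_k\geq-2/k$ and $m_k\{z_0\in F_k\}\leq1/k$.
This contradicts $(*)$, and proves the claim.

Fix such an $F$, and condition on the sequence up to a visit to $F$. By
\eqref{eq:markov}, the time until the next visit has a uniformly bounded
exponential moment. By \eqref{eq:markov} again, there is $n_1$ such that the
probability to visit $o$ within the next $n_1$ steps is bounded from below. So,
starting from $o$, the probability of making $k$ visits to $F$ without returning
to $o$ is at most $Ce^{-ck}$. The probability that these $k$ visits take more
than $n$ steps is at most $C^ke^{-cn}$. We conclude by taking
$k=\lfloor\delta n\rfloor$ with $\delta$ small.
\end{proof}

\subsection{The temporal distance}

Fix an equilibrium state $\mu=\nu_m$ and a symbol $o$ as above. A \emph{loop} is
a first return word from $o$ to $o$. Since $h(\mu)>0$, there are at least two
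loops. We write a bi-infinite sequence of loops as $(y,x)$, where $y$ is the past
and $x$ is the future, and we regard it as a point of $[o]\cap\Sigma^\#$. We fix
one such sequence $(y_*,x_*)$.

For a finite word $v$ of loops, let $\ell(v)$ be its length as a word in
$\Sigma$. Let $u(v)$ be the logarithm of the expansion of $E^u$ along the orbit
of $(y_*,vx_*)$ during the first $\ell(v)$ steps. It is a Birkhoff sum of the
H\"older function $z\mapsto J_{\rho(z)}(\pi z,E^u(z))$. So it changes by $O(1)$ if
we replace $y_*,x_*$ by other sequences. With (4) and (5), we get
\begin{equation}\label{eq:u}
|u(vw)-u(v)-u(w)|\leq C,\qquad c\,\ell(v)-C\leq u(v)\leq C\ell(v).
\end{equation}

Consider the absolutely convergent series
\begin{align*}
S(y,y';x)&=\sum_{j\geq0}\big[\rho\sigma^j(y,x)-\rho\sigma^j(y',x)\big],\\
U(y;x,x')&=\sum_{j<0}\big[\rho\sigma^j(y,x)-\rho\sigma^j(y,x')\big].
\end{align*}
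They are uniformly bounded. The \emph{temporal distance} is
\[
\Delta(y,y';x,x')=S(y,y';x)-S(y,y';x')+U(y;x,x')-U(y';x,x').
\]

\begin{lem}\label{lem:sep}
For every large $n$, there are words $a_1\neq a_2$ and $a_1',a_2'$, each made of
$n$ loops, and $c>0$ such that, for all $x,x',y,y'$,
\[
d\big(\pi(y,a_1x),\pi(y,a_2x')\big)\geq c,\qquad
d\big(\pi(ya_1',x),\pi(y'a_2',x)\big)\geq c.
\]
\end{lem}

\begin{proof}
As $\pi$ is finite-to-one on $\Sigma^\#$, there are $x_1,x_2$ with
$\pi(y_*,x_1)\neq\pi(y_*,x_2)$. By continuity, the images remain a definite
distance apart if we keep only $k$ loops on each side of the origin, for $k$
large, and modify the others. For $n\geq2k$, let $a_i$ consist of the last $k$
loops of $y_*$ followed by the first $n-k$ loops of $x_i$. The first inequality
follows from the last assertion of (1), applied along the common prefix of $a_1$
and $a_2$. The second one is symmetric.
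\end{proof}

\begin{lem}\label{lem:area}
For every word $v$ and all $x,x',y,y'$,
\begin{equation}\label{eq:upper}
|\Delta(y,y';vx,vx')|\leq Ce^{-u(v)}.
\end{equation}
Given words as in Lemma \ref{lem:sep}, there are $u_0,c>0$ such that, if
$u(v)\geq u_0$,
\begin{equation}\label{eq:lower}
|\Delta(ya_1',y'a_2';va_1x,va_2x')|\geq ce^{-u(v)}.
\end{equation}
\end{lem}

\begin{proof}
Let us consider $\Delta(y,y';x,x')$, where $x$ and $x'$ both begin with $v$. Fix
once and for all a chart $\Psi$ covering $o$. Take a chain adapted to $z=(y,x)$
with $\Psi_0=\Psi$, and let $k$ satisfy $n_k\leq\ell(v)<n_{k+1}$. By local
finiteness, $\Psi_k$ belongs to a fixed finite set of charts.

Apply (5) to $\sigma^{n_k}z'$, where $z'=(y,x')$, and to the chart $\Psi_k$. By
concatenation, we get a chain adapted to $z'$ which coincides with the first one
up to the index $k$. Let $q_2=G(q_1)$ and $q_2=G'(q_1)$ be the stable graphs of
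the two chains. By (3) and (5), the first contains the points $\pi(y,x)$ and
$\pi(y',x)$, and the second contains $\pi(y,x')$ and $\pi(y',x')$.

\emph{First step. The distance between the two graphs.} Consider two orbits of
$F_0,\dots,F_{k-1}$ which stay in the squares. Their difference $d_j$ satisfies
$d_{j+1}=M_jd_j$, where $M_j$ is the average of $DF_j$ on the segment joining
them. These matrices preserve the vertical cone and expand it, and they contract
$d_j$ as long as it stays outside. Hence $|d_j|\leq C(\kappa^j+\kappa^{k-j})$,
increasing $\kappa$ if necessary. For the same reason, a stable graph is
contracted exponentially under forward iteration.

Let us compare both orbits with that of $\pi z$. We see that $M_j$ differs from
the derivative of $F_j$ along the latter orbit by errors whose sum over $j$ is
bounded. The matrices contract slopes in the vertical cone. So, if $d_0$ is
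vertical, the angles between $d_j$ and the unstable direction of $\pi z$ also
have a bounded sum. The two growth rates are therefore comparable, that is,
$|d_k|\asymp e^{u(v)}|d_0|$.

We apply this to the points $(q_1,G(q_1))$ and $(q_1,G'(q_1))$. With
$\ve=e^{-u(v)}$, we obtain
\begin{equation}\label{eq:width}
|G'(q_1)-G(q_1)|\asymp\ve|d_k|\leq C\ve .
\end{equation}
At time $k$, these two points are within $C\kappa^k$ of the coordinates of
$\pi\sigma^{n_k}z$ and $\pi\sigma^{n_k}z'$. In the situation of
\eqref{eq:lower}, the latter points are a definite distance apart, by Lemma
\ref{lem:sep} and (1). If $u(v)$ is large, we thus have $|G'-G|\geq c\ve$
everywhere. In particular, $G'-G$ has constant sign.

\emph{Second step. The temporal distance is an area.} Join $\pi(y,x)$ to
$\pi(y',x)$ along the first stable graph. For a smooth function $T$, the
pull-back of $\alpha$ by $q\mapsto g^{T(q)}q$ is $\alpha+dT$. We apply this to the
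successive holonomies of the chain. The images of the arc have lengths tending to
$0$, so (5) shows that the integral of $\alpha$ on the arc is $S(y,y';x)$.

In the same way, $U(y;x,x')$ is the integral of $\alpha$ from $\pi(y,x')$ to
$\pi(y,x)$ along an unstable graph. Altogether, $\Delta(y,y';x,x')$ is the
integral of $\alpha$ on a quadrilateral with successive vertices
\[
\pi(y,x),\quad\pi(y',x),\quad\pi(y',x'),\quad\pi(y,x').
\]
Two of its sides lie on the graphs of $G$ and $G'$. The other two lie on unstable
graphs. By \eqref{eq:width} and the bounds on the slopes, they have length
$O(\ve)$.

Write $\Psi^*d\alpha=\omega\,dq_1\wedge dq_2$. The function $\omega$ does not
vanish, because $\Psi$ is transverse to the Reeb field. Put
$\Omega(q_1,q_2)=\int_{G(q_1)}^{q_2}\omega(q_1,q)\dd q$. The form
$\Psi^*\alpha+\Omega\,dq_1$ is closed. The function $\Omega$ vanishes on the graph
of $G$, and it is $O(\ve)$ on the two short sides. Hence
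\[
|\Delta(y,y';x,x')|=\Big|\int_I\Omega(q_1,G'(q_1))\dd q_1\Big|+O(\ve^2),
\]
where $I$ is the horizontal projection of the side lying on the graph of $G'$.
This proves \eqref{eq:upper}. In the situation of \eqref{eq:lower}, the length of
$I$ is bounded from below by Lemma \ref{lem:sep}. The integrand has constant sign
and modulus at least $c\ve$. This proves \eqref{eq:lower} for $u_0$ large.
\end{proof}

\subsection{The induced system}

Fix a large $n$. From now on, a \emph{letter} is a word of $n$ loops, and
\emph{words} are made of letters. Thus $a_1,a_2,a_1',a_2'$ are letters. Let $X$
be the space of futures, and $T$ the shift by one letter. Let $\hat m$ be the
normalized restriction of $m$ to $[o]$, and $m_+$ its marginal on $X$.

For a word $w$, let $\rho_w(y,x)=\sum_{j<\ell(w)}\rho\sigma^j(y,wx)$. Set
\begin{gather*}
\Gamma(y,x)=S(y,y_*;x)-U(y_*;x,x_*),\qquad
\pi'(y,x)=g^{\Gamma(y,x)}\pi(y,x),\\
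\tau_w(x)=\rho_w(y,x)-\Gamma(y,wx)+\Gamma(yw,x).
\end{gather*}
Then $\pi'(yw,x)=g^{\tau_w(x)}\pi'(y,wx)$. From the identity
$S(y,y_*;wx)=\rho_w(y,x)-\rho_w(y_*,x)+S(yw,y_*w;x)$, we get
\[
\tau_w(x)=\rho_w(y_*,x)+S(y_*w,y_*;x)+U(y_*;wx,x_*)-U(y_*;x,x_*).
\]
So $\tau_w$ indeed does not depend on $y$. Moreover, since
$U(y_*w;x,x')=\rho_w(y_*,x)-\rho_w(y_*,x')+U(y_*;wx,wx')$, we have
\begin{equation}\label{eq:roof}
\tau_w(x)-\tau_w(x')=\Delta(y_*w,y_*;x,x').
\end{equation}
Define the roof function $\tau$ on $X$ by $\tau(ax)=\tau_a(x)$, and let
$\bar\tau=\int\tau\dd m_+$. Finally, put $D(x,x')=e^{-u(v)}$, where $v$ is the
longest common prefix of $x$ and $x'$, and $u(\emptyset)=0$.

\begin{prop}\label{prop:model}
If $n$ is large and $\beta\in(0,1]$ is small, there are $C_0,c_0>0$ such that the
following holds for all letters $a$ and all words $v,w$.
\begin{enumerate}[{\rm (H1)}]
\item We have $m_+(wA)=\int_Ap_w\dd m_+$ for $A\subset X$, $\sum_ap_a=1$, and
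$|\log p_w(x)-\log p_w(x')|\leq C_0D(x,x')^\beta$.
\item We have $\sum_am_+[a]e^{c_0\ell(a)}<\infty$. The numbers $\tau_a(x)$,
$u(av)-u(v)$ and $u(va)-u(v)$ lie between $1$ and $C_0\ell(a)$.
\item We have $|\tau_w(x)-\tau_w(x')|\leq C_0D(x,x')$.
\item Assume that $w_i$ ends with $a_i'$ and $x_i\in[va_i]$ for $i=1,2$, and that
$u(v)\geq u_0$. Then
$|(\tau_{w_1}-\tau_{w_2})(x_1)-(\tau_{w_1}-\tau_{w_2})(x_2)|\geq c_0e^{-u(v)}$.
\item The measure $\mu$ is the image of $\bar\tau^{-1}\dd\hat m\dd\theta$, on the
set $\{0\leq\theta<\tau(x)\}$, under $(y,x,\theta)\mapsto g^\theta\pi'(y,x)$.
Moreover,
\begin{align*}
d\big(g^t\pi'(y,x),g^t\pi'(y',x)\big)&\leq C_0e^{-c_0t}&&(t\geq0),\\
d\big(g^t\pi'(y,ax),g^t\pi'(y,ax')\big)&\leq C_0D(x,x')^{c_0}
&&(0\leq t\leq\tau_a(x)).
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:u}, $\kappa^{\ell(v)}\leq e^{-\beta u(v)}$ for small $\beta$. So (H1)
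follows from \eqref{eq:gibbs}. The identity $\sum p_a=1$ holds almost everywhere
by recurrence, and everywhere by continuity.

The exponential moment in (H2) comes from Proposition \ref{prop:tail} and
\eqref{eq:markov}. The other bounds hold for large $n$, by \eqref{eq:u} and
because $\Gamma$ is bounded independently of $n$. Items (H3) and (H4) follow from
\eqref{eq:roof} and Lemma \ref{lem:area}, since
\[
\Delta(y_1,y_*;\cdot,\cdot)-\Delta(y_2,y_*;\cdot,\cdot)
=\Delta(y_1,y_2;\cdot,\cdot).
\]

The first assertion of (H5) holds because inducing, iterating and adding a
coboundary to the roof do not change the projected measure. For the two
estimates, write $g^t\pi'(z)=g^{t_j(z)}\pi(\sigma^jz)$, where
$t_j(z)=t+\Gamma(z)-\sum_{i<j}\rho(\sigma^iz)$. Choose $j\geq0$ such that $t_j$ is
bounded.

In the first estimate, $j\geq ct-C$. The two values of $t_j$ differ by a tail of
the series $S(y,y';x)$, which is $O(\kappa^j)$, and we conclude by (1). In the
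second estimate we can take $j\leq\ell(a)$. We have
\[
\Gamma(y,ax)-\Gamma(y,ax')=\Delta(y,y_*;ax,ax')-U(y;ax,ax').
\]
So the two values of $t_j$ differ by $O(\kappa^{\ell(v)}+e^{-u(v)})$, where $v$ is
the common prefix of $x$ and $x'$. We conclude again by (1).
\end{proof}

\section{The twisted transfer operators}\label{sec:spec}

In this section and the next, only (H1)--(H5) are used. Let $\B$ denote the
space of functions $f$ on $X$ for which
\[
\norm f=\sup|f|+\sup_{x\neq x'}\frac{|f(x)-f(x')|}{D(x,x')^\beta}<\infty.
\]
For $s\in\mathbb C$, define
\[
\Lp_sf(x)=\sum_ap_a(x)e^{-s\tau_a(x)}f(ax).
\]
By (H1)--(H3), this is a holomorphic family of bounded operators on $\B$ in a
half-plane $\re s>-s_0$, with $s_0>0$. We will often use the following
consequences of (H1) and (H2). The conditional probability of a letter $a$, given
the preceding ones, is comparable to $m_+[a]$. If $w$ has $N$ letters, then
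$D(wx,wx')\leq e^{-N}D(x,x')$.

\begin{prop}\label{prop:L2}
For every $b_0\in(0,1]$ there are $C,c>0$ such that, for all real $b$ with
$|b|\geq b_0$, all $n\geq0$ and all $f\in\B$,
\[
\norm{\Lp_{ib}^nf}_{L^2(m_+)}\leq Ce^{-cn}\norm f.
\]
\end{prop}

Fix $b_0$. All constants below are independent of $b$. Choose $A\geq0$ so large
that $2C_0e^{-A}\leq1$ and $\log b_0+A\geq\max(u_0,1)$. Set $L_b=\log|b|+A$. A word
$v$ is \emph{critical} if $u(v)\geq L_b$ while $u<L_b$ on its proper prefixes.
Distinct critical words define disjoint cylinders.

\subsection{Reaching the critical scale}

Regard the letters $\mathsf x_0,\mathsf x_1,\dots$ of a point of $X$ as random
variables under $m_+$. Let $\F_j$ be generated by $\mathsf x_0,\dots,\mathsf
x_{j-1}$. For $i\geq0$, let $S_i$ be the integer such that $\mathsf
x_i\dots\mathsf x_{S_i-1}$ is critical. It is a stopping time. The
\emph{overshoot} is $O_i=u(\mathsf x_i\dots\mathsf x_{S_i})-L_b$. Note that it
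includes one more letter.

\begin{lem}\label{lem:over}
There are $c_1,C_1>0$ such that $\E(e^{c_1O_i}\mid\F_j)\leq C_1$ on the event
$\{S_i>j\}$, for all $i,j$.
\end{lem}

\begin{proof}
Let $U_n=u(\mathsf x_i\dots\mathsf x_{n-1})$. Looking at the term $n=S_i-1$, we
see that, on $\{S_i>j\}$,
\[
e^{c_1O_i}\leq\sum_{n\geq\max(i,j)}\one_{U_n<L_b}\,e^{c_1(U_n-L_b)}\,
e^{c_1C_0(\ell(\mathsf x_n)+\ell(\mathsf x_{n+1}))}.
\]
For small $c_1$, the last factor has bounded conditional expectation given
$\F_n$. Since $U_{n+1}\geq U_n+1$, the sum of the remaining factors is at most
$(1-e^{-c_1})^{-1}$.
\end{proof}

Fix $B$ with $C_1e^{-c_1B}\leq1/2$. A critical word is \emph{good} if
$u(v)\leq L_b+B$. On $\{S_i>j\}$, the word $\mathsf x_i\dots\mathsf x_{S_i-1}$ is
good with conditional probability at least $1/2$ given $\F_j$.

\subsection{Cancellations}

Put $\delta(x,x')=(|b|D(x,x'))^\beta$. By (H1) and (H3), there is $C_2$ such that,
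for all words $w$ and whenever $\delta(x,x')\leq1$,
\begin{equation}\label{eq:weights}
\big|p_w(x)e^{-ib\tau_w(x)}-p_w(x')e^{-ib\tau_w(x')}\big|
\leq C_2\delta(x,x')p_w(x).
\end{equation}
Let $K=\max(4C_2,b_0^{-\beta})$. A bounded positive measurable function $G$
\emph{dominates} $f$ if $|f|^2\leq G$ and
\[
|f(x)-f(x')|\leq K\delta(x,x')\,G(x)^{1/2}\qquad\text{whenever }
\delta(x,x')\leq1.
\]
No regularity is required of $G$. The constant $\norm f^2$ dominates $f$, if
$f\neq0$.

\begin{lem}\label{lem:cancel}
There are $N\geq1$ and $\eta\in(0,1/2)$ with the following property. If $G$
dominates $f$, one can choose an index $j(v)\in\{1,2\}$ for each good word $v$ in
such a way that $(1-\eta\one_I)\Lp_0^NG$ dominates $\Lp_{ib}^Nf$, where
$I=\bigcup_v[va_{j(v)}]$.
\end{lem}

\begin{proof}
Write $f^+=\Lp_{ib}^Nf$ and $G^+=\Lp_0^NG$. In this proof, $w$ runs over words of
$N$ letters. By \eqref{eq:weights}, (H1) and the Cauchy--Schwarz inequality, if
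$\delta(x,x')\leq1$ then
\[
|f^+(x)-f^+(x')|\leq\big(C_2+e^{C_0}Ke^{-\beta N}\big)\,\delta(x,x')\,
G^+(x)^{1/2}.
\]
For large $N$, the constant is at most $K/2$. So the second condition of
domination holds with $G^+/2$, and hence with any larger function.

Let $F_w(x)=e^{-ib\tau_w(x)}f(wx)$. Then $f^+=\sum p_wF_w$, and
\begin{equation}\label{eq:variance}
G^+(x)-|f^+(x)|^2=\sum_wp_w(x)\Big[(G-|f|^2)(wx)+|F_w(x)-f^+(x)|^2\Big]\geq0.
\end{equation}
It remains to show that, for each good $v$, we have $|f^+|^2\leq(1-\eta)G^+$ on
one of the two cylinders $[va_1]$, $[va_2]$. Suppose that this fails at points
$x_1\in[va_1]$ and $x_2\in[va_2]$.

Fix two words $w_1,w_2$ of $N$ letters, ending with $a_1'$ and $a_2'$. Let
$p_*=\min_i\inf p_{w_i}>0$ and $\ve=(\eta/p_*)^{1/2}$. We take $\eta$ so small
that $\ve\leq1/10$. For $x\in\{x_1,x_2\}$ and $i=1,2$, the identity
\eqref{eq:variance} gives
\[
|F_{w_i}(x)-f^+(x)|\leq2\ve|f^+(x)|,\qquad G(w_ix)\leq2|f(w_ix)|^2.
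\]
The first inequality shows that $F_{w_1}/F_{w_2}=1+O(\ve)$ at both points. As
$\delta(x_1,x_2)\leq1$, the second one and domination show that
$f(w_ix_2)/f(w_ix_1)=1+O(Ke^{-\beta N})$. Consequently,
\[
e^{i\Theta}=1+O(\ve+Ke^{-\beta N}),\qquad
\Theta=b\big[(\tau_{w_1}-\tau_{w_2})(x_1)-(\tau_{w_1}-\tau_{w_2})(x_2)\big],
\]
with absolute implied constants. On the other hand, $v$ is good, so (H3) and (H4)
give $c_0e^{-A-B}\leq|\Theta|\leq2C_0e^{-A}\leq1$. This is a contradiction if we
choose first $N$ large and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
Let $\norm f=1$ and $G_0=1$. Lemma \ref{lem:cancel} gives, by induction, sets
$I_k$ and functions $G_k=(1-\eta\one_{I_k})\Lp_0^NG_{k-1}$ dominating
$\Lp_{ib}^{kN}f$. By (H1),
\[
\int|\Lp_{ib}^{nN}f|^2\dd m_+\leq\int G_n\dd m_+=\E\prod_{k=1}^n\Xi_k,\qquad
\Xi_k=1-\eta\one_{I_k}\circ T^{kN}.
\]
The variable $\Xi_k$ is determined by the letters of index at most $S_{kN}$. It
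equals $1-\eta$ exactly when the critical word starting at $kN$ is good and is
followed by a prescribed letter, $a_1$ or $a_2$. On $\{S_{kN}>j\}$, the
conditional probability of this event given $\F_j$ is at least some constant
$p>0$.

By Lemma \ref{lem:over} and Jensen's inequality, we can fix $\varrho>1$ so close
to $1$ that, on $\{S_{kN}>j\}$,
\begin{equation}\label{eq:onestep}
\E\big(\Xi_k\,\varrho^{1+O_{kN}}\mid\F_j\big)\leq
\varrho\,C_1^{(\log\varrho)/c_1}-\eta p\leq1.
\end{equation}
We now prove, by downward induction on $k$, that for all $j$
\begin{equation}\label{eq:induction}
\E\Big(\prod_{i=k}^n\Xi_i\;\Big|\;\F_j\Big)\leq\varrho^{k-n-1}
\quad\text{on }\{S_{kN}>j\}.
\end{equation}
This is trivial for $k>n$. For $k\leq n$, let $j'=S_{kN}+1$, and let $k'$ be the
least integer greater than $k$ with $S_{k'N}>j'$. Both $k'$ and $\Xi_k$ are known
at the stopping time $j'$.

If $k<i<k'$, then $u(\mathsf x_{iN}\dots\mathsf x_{j'-1})\geq L_b$. By (H2), this
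implies $O_{kN}\geq(i-k)N$. Hence $k'-k\leq1+O_{kN}$. We bound by $1$ the factors
$\Xi_i$ with $k<i<k'$, and we apply the induction hypothesis to $k'$ at time $j'$.
The left side of \eqref{eq:induction} is then at most
\[
\varrho^{k-n-1}\,\E\big(\Xi_k\,\varrho^{k'-k}\mid\F_j\big).
\]
So \eqref{eq:induction} follows from \eqref{eq:onestep}.

Taking $k=1$ and $j=0$, we get $\int G_n\dd m_+\leq\varrho^{-n}$. The other
iterates are covered because $\Lp_{ib}$ does not increase the $L^2$ norm.
\end{proof}

\subsection{The resolvent}

\begin{cor}\label{cor:resolvent}
There is $s_1\in(0,s_0)$ such that the series $\sum_{n\geq0}\Lp_s^n$, defined for
$\re s>0$ as an operator from $\B$ to $L^2(m_+)$, extends meromorphically to a
neighborhood of $\{\re s\geq-s_1\}$. Its only pole is at $0$. This pole is
simple, with residue $f\mapsto\bar\tau^{-1}\int f\dd m_+$. The extension is
bounded on $\{|\re s|\leq s_1,\ |s|\geq s_1\}$.
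\end{cor}

\begin{proof}
By (H1) and (H2), $(T,m_+)$ is a Gibbs--Markov map with full branches, and
elements of $\B$ are H\"older for its symbolic metric. So
$\sup|\Lp_0^nf-\int f\dd m_+|\leq Ce^{-cn}\norm f$, see \cite{AD}. By (H1), we also
have $\norm{\Lp_0^nf}\leq C\sup|f|+Ce^{-\beta n}\norm f$. Hence $\Lp_0$ has a
spectral gap on $\B$. For small $s$, the operator $\Lp_s$ has a simple leading
eigenvalue $1-\bar\tau s+O(s^2)$. This gives the required description on a disc
$|s|\leq3b_0$, for some $b_0\in(0,1]$ with $b_0<s_0$.

Now let $|b|\geq2b_0$, $\norm f=1$ and $\norm h_{L^2}=1$. The holomorphic function
$s\mapsto\int h\cdot\Lp_s^nf\dd m_+$ is bounded by $C^n$ on the disc
$|s-ib|\leq b_0$. By Proposition \ref{prop:L2}, it is bounded by $Ce^{-cn}$ on the
vertical diameter of this disc. We apply the two constants theorem in each
half-disc. It shows that the function is bounded by $Ce^{-cn/2}$ at the points
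$ib+s'$ with $s'$ real and $|s'|\leq2s_1$, where $s_1\leq b_0/2$ is small and
independent of $b$. The series therefore converges uniformly at these points.
\end{proof}

\section{Decay of correlations}\label{sec:corr}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Existence and finiteness were proved in Propositions \ref{prop:limit} and
\ref{prop:tail}. Let $\psi_1,\psi_2$ have $\Co^\vartheta$ norm at most $1$, with
$\int\psi_1\dd\mu=0$, and put $\Co(t)=\int\psi_1\cdot\psi_2\circ g^t\dd\mu$. We
take $\beta\leq c_0\vartheta$ in Proposition \ref{prop:model}.

Let $T^t$ be the suspension semiflow on
$X^\tau=\{(x,\theta):0\leq\theta<\tau(x)\}$. Let $\hat m_x$ be the conditional law
of the past given the future $x$, and set
\[
\bar\psi_1(x,\theta)=\int\psi_1\big(g^\theta\pi'(y,x)\big)\dd\hat m_x(y).
\]
By (H1), $\hat m_x$ and $\hat m_{x'}$ are $O(D(x,x')^\beta)$ apart in total
variation. With (H5), this gives
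\begin{equation}\label{eq:average}
|\bar\psi_1(ax,\theta)-\bar\psi_1(ax',\theta)|\leq CD(x,x')^\beta
\end{equation}
whenever both sides are defined. For a measurable function $H$ on $X^\tau$ with
$|H|\leq1$, let
\[
\Co_H(t)=\bar\tau^{-1}\int_{X^\tau}\bar\psi_1\cdot H\circ T^t\dd m_+\dd\theta
\qquad(t\geq0),
\]
and let $\Co_H(t)=0$ for $t<0$.

\emph{First step. The Laplace transform.} We split the time integral according to
the number of returns to the base. For $\re s>0$, this gives
\[
\bar\tau\int_0^\infty e^{-st}\Co_H(t)\dd t=I_0(s)+\sum_{n\geq0}\int
h_s\cdot\Lp_s^nf_s\dd m_+,
\]
where
\begin{align*}
I_0(s)&=\int_X\int_{0\leq\theta\leq\theta'<\tau(x)}e^{-s(\theta'-\theta)}
\bar\psi_1(x,\theta)H(x,\theta')\dd\theta\dd\theta'\dd m_+(x),\\
h_s(x)&=\int_0^{\tau(x)}e^{-s\theta}H(x,\theta)\dd\theta,\\
f_s(x)&=\sum_ap_a(x)\int_0^{\tau_a(x)}e^{-s(\tau_a(x)-\theta)}
\bar\psi_1(ax,\theta)\dd\theta.
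\end{align*}
Decrease $s_1$ if necessary. By (H1)--(H3) and \eqref{eq:average}, these three
functions are holomorphic near the strip $|\re s|\leq s_1$, with values in
$\mathbb C$, $L^2(m_+)$ and $\B$ respectively. They satisfy
\[
|I_0(s)|\leq C,\qquad\norm{h_s}_{L^2}\leq C,\qquad\norm{f_s}\leq C(1+|s|).
\]
Moreover, $\int f_0\dd m_+=\bar\tau\int\psi_1\dd\mu=0$, which removes the pole in
Corollary \ref{cor:resolvent}. The Laplace transform of $\Co_H$ is therefore
holomorphic on the strip. It is bounded there by $C(1+|s|)$, uniformly in $H$.

\emph{Second step. Inversion.} Let $k$ be a smooth probability density supported
in $(-1,1)$, and let $k_\ve(t)=\ve^{-1}k(t/\ve)$ for $0<\ve\leq1$. On the strip,
the Laplace transform of $k_\ve$ is $O((1+\ve|s|)^{-3})$. In the inversion formula
for $k_\ve*\Co_H$, we move the line of integration from $\re s=s_1$ to
$\re s=-s_1$. We obtain
\begin{equation}\label{eq:smooth}
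|k_\ve*\Co_H(t)|\leq C\ve^{-2}e^{-s_1t}.
\end{equation}

\emph{Third step. Back to the manifold.} Given $t\geq1$, take
$H(x,\theta)=\psi_2(g^{t+\theta}\pi'(y_*,x))$. By (H5), replacing $y_*$ by any
other past changes this function by $O(e^{-c_0\vartheta t})$. Hence
\[
\Co(t+t')=\Co_H(t')+O(e^{-c_0\vartheta t})
\]
uniformly in $t'\geq0$. The function $\Co$ is $\vartheta$-H\"older. Averaging
over $t'\in(t-\ve,t+\ve)$ and using \eqref{eq:smooth}, we get
\[
|\Co(2t)|\leq C\big(\ve^\vartheta+e^{-c_0\vartheta t}+\ve^{-2}e^{-s_1t}\big).
\]
The choice $\ve=e^{-s_1t/3}$ finishes the proof.
\end{proof}

\section{Relationships with earlier work}\label{sec:rel}

\subsubsection*{Gou\"ezel--Liverani}
Our potentials are, up to regularity, the Grassmannian weights of \cite{GL}. The
total weight of the branches in Lemma \ref{lem:main} plays the role of the sums
over the pieces of an iterated leaf which give the spectral radius there. In the
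absence of cones, Yomdin's lemma replaces the invariance of the family of leaves.
The lift to $\G$ is also what makes $\bar\phi$ and $u$ H\"older on the shift.
Unlike \cite{GL}, we perform the final spectral analysis on a symbolic model.

\subsubsection*{Buzzi--Crovisier--Sarig, Zang, Burguet--Luo--Yang}
The inequality \eqref{eq:entropy} is a form of the entropy bound of \cite{BCS1}
for surface diffeomorphisms. The measure $\omega_\infty$ corresponds to the
neutral blocks of that paper. Zang \cite{Za} adapted this circle of ideas to flows
and proved finiteness for $\phi=0$. Corollary \ref{cor:tight} for $\phi=0$ is
contained in \cite{BLY}, where finiteness is also obtained for potentials of
small oscillation. Potentials for surface diffeomorphisms are treated in
\cite{LuY}, and diffeomorphisms in higher dimension in \cite{BLT}. Going from
Pesin blocks to finite sets of symbols, and then to exponential tails, is the
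strategy of \cite{BCS2}. None of these works gives a rate of mixing for a flow.

\subsubsection*{Dolgopyat}
Dominating pairs and the $L^2$ argument come from \cite{Do}. Their use with
infinitely many branches, and the passage from a semiflow to a flow, follow
\cite{BV,AGY}. Measures which need not be doubling have been handled in other
settings in \cite{St,TZ,DV,LP}. Here this is done by Lemma \ref{lem:over} and the
induction \eqref{eq:induction}, which need nothing beyond exponential tails. The
interpretation of the temporal distance as a symplectic area is classical, see
\cite{Ot,Li}. The two-sided estimate of Lemma \ref{lem:area}, valid for all
words, is what allows us to dispense with any smoothness of the stable
lamination.

\section{Examples}\label{sec:ex}

\subsection{Potentials on the manifold}
Let $\phi$ be a H\"older function on $M$. Every ergodic measure has a lift to
$\G$ with $\int J\geq0$, so $P_0(\phi)=\max_\nu\int\phi\dd\nu$. Ergodic measures
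which are not hyperbolic have zero entropy. Hence $P(\phi)>P_0(\phi)$ holds if
and only if the topological pressure exceeds $\max_\nu\int\phi\dd\nu$, that is,
if and only if no equilibrium state in the usual sense has zero entropy. In this
case the two notions of ergodic equilibrium state coincide. The condition holds,
for instance, if $\max\phi-\min\phi$ is smaller than the topological entropy.

\subsection{Geodesic flows}
The geodesic flow of a smooth Riemannian metric on a closed surface is a Reeb
flow. In genus at least two its entropy is always positive, since the fundamental
group has exponential growth. So Corollary \ref{cor:mme} applies to \emph{every}
smooth metric on such a surface. If the metric has no conjugate points, the
measure of maximal entropy is moreover unique \cite{CKW}.

Suppose now that the curvature is nonpositive. Burns, Climenhaga, Fisher and
Thompson \cite{BCFT} proved that, for each $q<1$, the multiple $q\varphi^u$ of the
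geometric potential has a unique equilibrium state $\mu_q$, and that $\mu_q$ is
fully supported and Bernoulli. The measure $\mu_0$ is Knieper's measure.

\begin{cor}
On a closed smooth surface of genus at least two with nonpositive curvature,
$\mu_q$ is exponentially mixing for H\"older observables, for every $q<1$.
\end{cor}

\begin{proof}
Take $\phi=-qJ$. For an ergodic measure $\nu$ we have
$\int\varphi^u\dd\nu=-\lambda(\nu)$. As $\mu_q$ has positive entropy, it is
hyperbolic, and it realizes $P(\phi)$. It remains to check the gap.

If $0\leq q<1$, then $P_0(\phi)\leq0$. The Liouville measure has an ergodic
component $\nu$ with $h(\nu)=\lambda(\nu)>0$, by Pesin's theory. So
$P(\phi)\geq(1-q)\lambda(\nu)>0$.

If $q<0$, then $P_0(\phi)=|q|\lambda(\nu)$, where $\nu$ is an ergodic measure
with maximal exponent. Thus $P(\phi)\geq h(\nu)+P_0(\phi)$. If
$P(\phi)=P_0(\phi)$, then $\nu$ is an equilibrium state with zero entropy, which
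contradicts the uniqueness of $\mu_q$.
\end{proof}

\begin{rem}
Our theorem says nothing about $q=1$. There the gap closes, and for the Liouville
measure on some of these surfaces polynomial bounds have been obtained
\cite{LMM}. The contact assumption cannot simply be dropped either, since mixing
Axiom~A flows may fail to mix exponentially \cite{Ru}. Finally, our rate of
mixing is not explicit, because of the compactness arguments in Section
\ref{sec:var}.
\end{rem}

\end{document}
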